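\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\UH}{\mathcal{UH}}\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[A smooth Ma\~n\'e--Bochi theorem]{A Ma\~n\'e--Bochi theorem for smooth
one-frequency Schr\"odinger cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every one-frequency Schr\"odinger cocycle on the boundary of uniform
hyperbolicity is a $C^r$ limit of Schr\"odinger cocycles with zero Lyapunov exponent if
and only if $r<2$ or the frequency satisfies $\beta(\alpha)=\infty$. The approximation is
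possible at every energy of the spectrum, in $C^\infty$ when $\beta(\alpha)=\infty$, and in
$C^r$, $r<2$, for almost every frequency. Nothing is assumed about the shape or the size of
the potential.

\medskip\noindent
Keywords: Schr\"odinger cocycle; Lyapunov exponent; Liouville frequency;
Ma\~n\'e--Bochi theorem.
\end{abstract}
\maketitle

\section{Introduction}

Let $\alpha$ be irrational and let $v$ be a continuous real function on $\T=\R/\Z$. We
study the operator on $l^2(\Z)$ given by
\[
(H_v(x)\psi)(n)=\psi(n+1)+\psi(n-1)+v(x+n\alpha)\psi(n).
\]
The coupling constant is included in $v$. The transfer matrices at energy $E$ are
\[
A_n(x)=S\big(E-v(x+(n-1)\alpha)\big)\cdots S\big(E-v(x)\big),\qquad
S(b)=\begin{pmatrix}b&-1\\1&0\end{pmatrix},
\]
and the Lyapunov exponent (LE) of the Schr\"odinger cocycle is
\[
L(E,v)=\lim_{n\to\infty}\frac1n\int_\T\log\|A_n(x)\|\,dx\ge0 .
\]
The limit is an infimum, so $L$ is upper semicontinuous in $(E,v)\in\R\times C^0$.

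The spectrum $\Sigma(v)$ does not depend on $x$, and it is $1$-Lipschitz in $v\in C^0$ for
the Hausdorff distance. By Johnson's theorem, the cocycle is uniformly hyperbolic exactly
when $E\notin\Sigma(v)$, and $L$ is continuous at such points. The integrated density of
states (IDS) $N(E)=N(E,v)$ is jointly continuous, and Thouless' formula reads
\begin{equation}\label{thouless}
L(E,v)=\int\log|E-t|\,dN(t).
\end{equation}
See \cite{DF} for these facts and for the Floquet theory used below.

\subsection{The main results}
Let $p_n/q_n$ be the continued fraction approximants of $\alpha$, and put
\[
\beta(\alpha)=\limsup_{n\to\infty}\frac{\log q_{n+1}}{q_n}.
\]
For $0\le r\le\infty$ we write $C^r=C^r(\T,\R)$. For non-integer $r$ this means the closure
of $C^\infty$ in the H\"older norm. Let
\[
\UH^r(E)=\{v\in C^r:\ E\notin\Sigma(v)\}.
\]
By a gap we mean any component of $\R\setminus\Sigma(v)$, bounded or not. The boundary
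$\partial\UH^r(E)$ contains every $v\in C^r$ for which $E$ is an endpoint of a gap, or a
limit of such endpoints.

The theorem of Ma\~n\'e and Bochi \cite{Ma,Bo} says that a continuous
$\mathrm{SL}(2,\R)$ cocycle which is not uniformly hyperbolic is a $C^0$ limit of cocycles
with zero LE. Our first result determines how much smoothness this phenomenon survives.

\begin{theorem}\label{main}
Let $\alpha$ be irrational, $0\le r\le\infty$ and $E\in\R$. The following are equivalent.
\begin{itemize}
\item[(a)] $r<2$ or $\beta(\alpha)=\infty$.
\item[(b)] Every $v\in\partial\UH^r(E)$ is a $C^r$ limit of potentials $w$ with $L(E,w)=0$.
\end{itemize}
\end{theorem}

The second result removes the restriction to the boundary.

\begin{theorem}\label{full}
There is a set $\mathcal A$ of frequencies of full Lebesgue measure for which the
following hold.
\begin{itemize}
\item[(i)] Let $\alpha$ be any irrational number. If $v\in C^\infty$, $E\in\Sigma(v)$ and
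$100L(E,v)<\beta(\alpha)$, then $v$ is a $C^\infty$ limit of potentials $w$ with $L(E,w)=0$.
\item[(ii)] Suppose that $\beta(\alpha)=\infty$ and $0\le r\le\infty$, or that
$\alpha\in\mathcal A$ and $r<2$. Then every $v\in C^r$ with $E\in\Sigma(v)$ is a $C^r$ limit
of potentials $w$ with $L(E,w)=0$. Hence $L(E,\cdot)$ is continuous at $v\in C^r$ if and
only if the cocycle is uniformly hyperbolic or has zero LE.
\end{itemize}
\end{theorem}

\begin{corollary}\label{generic}
Let $\alpha$ and $r$ be as in Theorem \ref{full}(ii). For a residual set of $v\in C^r$, the
LE vanishes on a dense $G_\delta$ subset of $\Sigma(v)$. In particular, it is discontinuous
in $E$ at every point of $\Sigma(v)$ where it is positive. If $\beta(\alpha)=\infty$, then
for a residual set of $v\in C^r$ neither the IDS nor the LE is H\"older continuous on any
open interval meeting $\Sigma(v)$.
\end{corollary}

\begin{remark}
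A $C^2$ function is of $\cos$-type if it has exactly two critical points, both
nondegenerate. For large $\cos$-type potentials and $\beta(\alpha)<\infty$, the LE is
positive \cite{WZ,LK} and H\"older continuous \cite{LWY}. By Theorem \ref{main}, the
hypotheses $r\ge2$ and $\beta(\alpha)<\infty$ of these results are exactly the conditions
under which positivity can be stable on $\partial\UH^r(E)$. Liang, Wang and You \cite{LWY}
conjectured that H\"older continuity fails in general when $\beta(\alpha)=\infty$.
Corollary \ref{generic} confirms this for generic potentials, including generic
$\cos$-type potentials of any size.
\end{remark}

\begin{remark}
Let $v(x)=2\lambda\cos2\pi x$ with $\lambda>1$. Then $\Sigma(v)$ is a Cantor set \cite{AJ},
on which $L=\log\lambda$ \cite{BJ}. So for every irrational $\alpha$, every $E\in\Sigma(v)$
and every $r<2$, an arbitrarily $C^r$-small change of the almost Mathieu potential makes the
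LE at $E$ vanish. The change can be $C^\infty$-small if $\beta(\alpha)>100\log\lambda$.
\end{remark}

\begin{remark}
We make no attempt to optimize the constant $100$. The set $\mathcal A$ enters only through
the Cantor spectrum theorem of Goldstein and Schlag \cite{GS2}; see \cite{HSY} for recent
work on Cantor spectrum at a fixed Diophantine frequency. When $r<2$,
$\beta(\alpha)<\infty$ and $\alpha\notin\mathcal A$, we do not treat the potentials outside
the closure of $\UH^r(E)$, except those covered by Theorem \ref{full}(i).
\end{remark}

\subsection{Related results and some remarks}
In the $C^0$ topology, Furman \cite{Fu} showed that the LE is discontinuous at nonuniform
cocycles, and Bochi \cite{Bo} proved the approximation by zero exponents. Related $C^0$
results for Schr\"odinger cocycles are in \cite{AD,ABD}. In the analytic topology the
situation is the opposite. The LE is continuous for every irrational frequency \cite{BJ}.
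Where it is positive, it is H\"older continuous under arithmetic conditions \cite{GS1,HS}.
Continuity extends to some Gevrey classes; see \cite{Wa} and the references there.

For smooth potentials, most positive results concern the $\cos$-type class at large
coupling. They include localization \cite{Si,FSW,FV}, positivity and continuity of the LE
\cite{WZ,LK,LWY}, and $\frac12$-H\"older continuity, which is optimal at gap edges
\cite{XGW}. Avila and Krikorian \cite{AK} proved that the LE is smooth on smooth monotonic
cocycles. These are not homotopic to a constant, so they are not Schr\"odinger cocycles.

The closest earlier work is that of Wang and You \cite{WY1,WY2}. For frequencies of bounded
type they constructed smooth Schr\"odinger cocycles at which the LE is discontinuous, and
which are limits of cocycles with zero LE. Gevrey examples were given in \cite{GWYZ}, and
examples of discontinuity in the energy in \cite{XZ}. In these constructions the coupling
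is large and the limiting potential is specially built. Theorems \ref{main} and \ref{full}
apply to a given potential. For the almost Mathieu operator with well approximated
frequencies, the failure of H\"older continuity of the IDS is due to Avila, Last, Shamis
and Zhou \cite{ALSZ}.

We use Ma\~n\'e's idea of cancelling the expansion along the columns of a tower. As in
\cite{WY1,WY2}, the cancellation comes from making the stable and unstable directions agree
for many phases in a short interval. If the interval has length $\rho$, the perturbation is
$C^r$-small only when some eigenvalue, as a function of the phase, is already constant up
to $o(\rho^r)$. The main work is to find such an eigenvalue for an arbitrary potential.

At a gap edge, a variational problem gives flatness of order $\rho^2$. Here the difficulty
is to keep the perturbed cocycle uniformly hyperbolic, so that the step can be repeated.
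For a Liouville frequency we create a well at an extremum of a band of the periodic
approximant. An eigenfunction in the well changes slowly from one period to the next, and
interpolating it gives flatness of every order. This is suggested by the semiclassical
analysis of Harper's equation by Helffer and Sj\"ostrand \cite{HSj}, although our argument
is elementary.

Section 2 contains lemmas on products of matrices and on the spectrum. In Section 3 we show
that the LE can be reduced by a fixed factor. Two lemmas needed there are proved in
Section 4. The main results are deduced in Section 5, and some elementary facts are
collected in the appendix.

\section{Preliminaries}
Since $L(E,v)=L(0,v-E)$, we usually take $E=0$ and write $L(v)=L(0,v)$. For a large index
$n$ we put
\begin{gather*}
p=p_n,\quad q=q_n,\quad \ell=q_{n+1},\quad h=q\alpha-p,\quad \rho=|h|,\\
\ell'=\lfloor(\ell-1)/2\rfloor,\qquad \Lambda=\Z\cap[-\ell',\ell'],\qquad
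W=\Z\cap[-\ell/8,\ell/8].
\end{gather*}
Then $\frac12\le\ell\rho\le1$. If $I$ is a half-open interval of length $\rho$, the
intervals $I+j\alpha$, $j\in\Lambda$, are disjoint (see Section \ref{arith}). Constants $C$
do not depend on $n$ or on the phase. We write $H_\Delta$ for the Dirichlet restriction of
$H$ to an interval $\Delta\subset\Z$. We fix a smooth function $0\le\chi\le1$ which is
supported in $(-\frac12,\frac12)$ and equals $1$ on $[-\frac14,\frac14]$.

\subsection{Lemmas for products of matrices}

\begin{lemma}\label{upper}
Let $v\in C^0$ and $L'>L(v)$. There are $C,\delta>0$ such that
$\|S(b_{k-1})\cdots S(b_0)\|\le Ce^{L'k}$ whenever $|b_j+v(x+j\alpha)|\le\delta$ for some
$x$ and all $0\le j<k$.
\end{lemma}
\begin{proof}
By \cite{Fu}, $\sup_x\|A_m(x)\|<e^{L'm}$ for some $m$. This strict inequality survives a
small change of the factors. Cut the product into blocks of length $m$.
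\end{proof}

\begin{lemma}\label{cancel}
Let $L=L(v)>0$, and let $v_n\to v$ uniformly along a sequence of indices $n$. Let $M_n(x)$
be the transfer matrix of $H_{v_n}(x)$ across $\Lambda$ at energy $0$.
\begin{itemize}
\item[(a)] Let $\log D_n=o(\ell)$ and let $n$ be large. Suppose that $H_{v_n}(x)\psi=0$ on
$\Lambda$, and that for some $j_0\in W$ we have $\psi(j_0)\ne0$ and
$|\psi(j)|\le D_n|\psi(j_0)|$ for $|j|\le\ell'+1$. Then $\|M_n(x)\|\le e^{2L\ell/3}$.
\item[(b)] Suppose that $\|M_n(x)\|\le e^{3L\ell/4}$ on a set $X_n$ of measure at least
$\rho/8$ which lies in an interval of length $\rho$. Then
$\limsup L(v_n)\le\frac{63}{64}L$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Write $M_n=PQ$, where $Q$ covers the sites $j<j_0$. Let $Y$ be the unit vector in the
direction $(\psi(j_0),\psi(j_0-1))$. Then $|PY|\le2D_n$ and $|Q^{-1}Y|\le 2D_n$. Since
$\det Q=1$, we have $|Q^TY^\perp|=|Q^{-1}Y|$. Hence
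\[
\|PQ\|\le|PY||Q^TY|+|PY^\perp||Q^TY^\perp|\le2D_n(\|P\|+\|Q\|).
\]
Both $P$ and $Q$ have at most $5\ell/8+1$ factors. Apply Lemma \ref{upper} with $L'$ close
to $L$.

(b) Along a typical orbit, place a translate of $\Lambda$ around each visit to $X_n$. These
translates are disjoint and have density $f=|\Lambda||X_n|\ge\frac1{16}-o(1)$. Apply
Lemma \ref{upper} to the stretches between them. The ergodic theorem gives
\[
L(v_n)\le\tfrac34L\ell|X_n|+(1-f)L'+|X_n|\log C=\tfrac34Lf+(1-f)L'+o(1).
\]
Let $n\to\infty$ and then $L'\downarrow L$.
\end{proof}

\subsection{The spectrum and two known theorems}

\begin{lemma}\label{return}
If $0<\dist(0,\Sigma(v))\le\delta<1$, then the gap containing $0$ has an endpoint $E$ with
$|E|\le\sqrt\delta$ and $L(E,v)\le L(v)/(1-\sqrt\delta)$.
\end{lemma}
\begin{proof}
By \eqref{thouless} and monotone convergence, $L(\cdot,v)$ is concave and continuous on the
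closure of the gap. Let $a$ be the endpoint nearest to $0$, say $a<0$. If $a+\sqrt\delta$
is in the gap, concavity and $L\ge0$ give $L(v)\ge(1-\sqrt\delta)L(a,v)$. Otherwise both
endpoints are within $\sqrt\delta$ of $0$, and at one of them the LE is at most $L(v)$.
\end{proof}

\begin{lemma}\label{baire}
Let $\mathcal Y$ be a $G_\delta$ subset of $C^r$. Suppose that every $v\in\mathcal Y$ with
$L(v)>0$ is a limit of $v_k\in\mathcal Y$ with $\limsup L(v_k)<L(v)$. Then $L=0$ on a dense
subset of $\mathcal Y$.
\end{lemma}
\begin{proof}
The space $\mathcal Y$ is completely metrizable. So the upper semicontinuous function
$L|_{\mathcal Y}$ is continuous on a residual set, and it must vanish there.
\end{proof}

The next two theorems are used only in Section 5.

\begin{theorem}[\cite{LK}; see {\cite[Theorem 2.1]{LWY}}]\label{LKthm}
Let $u$ be of $\cos$-type and $\beta(\alpha)<\infty$. There is $\lambda_0$ such that
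$L(E,\lambda u)\ge\frac12\log\lambda$ for all $E\in\R$ and $\lambda\ge\lambda_0$.
\end{theorem}

\begin{theorem}[\cite{GS2}]\label{GSthm}
Let $u$ be real analytic. Suppose that its LE is positive for all frequencies in an
interval $\Omega$ and all energies in an open interval $J$. Then $\Sigma(u)\cap J$ is
nowhere dense for almost every $\alpha\in\Omega$.
\end{theorem}

\section{The reduction theorems}

\subsection{Gap edges}

\begin{theorem}\label{edge}
Let $\alpha$ be irrational and $v\in C^2$. Suppose that $0$ is an endpoint of a gap and
that $L=L(v)>0$. Then there are $v_n\in C^{1,1}$, converging to $v$ in $C^r$ for every
$r<2$, such that
\[
0\notin\Sigma(v_n),\qquad\limsup L(v_n)\le\tfrac{63}{64}L.
\]
\end{theorem}

\begin{proof}
Conjugation by $(-1)^j$ takes $H_v$ to $-H_{-v}$. So we may assume that
$(0,3d)\cap\Sigma(v)=\varnothing$ for some $d>0$. Write $H=H_v$ and put
\[
\eta=C_1\rho^2,\qquad R(x)=(\eta-H(x))^{-1},
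\]
where the constant $C_1$ is fixed in Step 1. For large $n$ we have $\eta<d$, and hence
\begin{equation}\label{Rbound}
\|R\|\le1/\eta,\qquad R\ge-1/(2d).
\end{equation}
We need the following estimate, whose proof is postponed to Section 4.

\begin{lemma}\label{decay}
For large $n$, all $x$ and all $|j-k|\ge\ell/2$, we have $|R(x)(j,k)|\le e^{-L|j-k|/2}$.
\end{lemma}

\textbf{Step 1. A semiconvex function.} Let
\[
\mu(x)=\eta\max\{\langle\varphi,R(x)\varphi\rangle:\
\operatorname{supp}\varphi\subset W,\ \|\varphi\|=1\}\in[-1,1].
\]
We claim that if $C_1$ is large, then
\begin{equation}\label{mu}
\mu(x)+\frac{x^2}{2\rho^2}\ \text{ is convex on }\R,\qquad\max\mu\ge\frac25 .
\end{equation}
Let $\psi=R\varphi$, and let primes denote derivatives in $x$. By \eqref{Rbound},
\[
\langle\varphi,R\varphi\rangle''=\langle\psi,H''\psi\rangle+2\langle H'\psi,RH'\psi\rangle
\ge-\big(\|v''\|_\infty+\|v'\|_\infty^2/d\big)\eta^{-2}.
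\]
This proves the convexity once $C_1\ge\|v''\|_\infty+\|v'\|_\infty^2/d$.

For the second claim, let $F=(H(0)-d)^2$. The bottom of its spectrum is $d^2$. Its entries
are bounded and vanish for $|j-k|>2$. Choose functions $\chi_i$ on $\Z$, each supported in
a translate of $W$, such that $\sum_i\chi_i^2=1$ and
$\sum_i(\chi_i(j)-\chi_i(k))^2\le C|j-k|^2/\ell^2$. For real $\psi$, the IMS localization
formula gives
\begin{align*}
\sum_i\langle\chi_i\psi,F\chi_i\psi\rangle
&=\langle\psi,F\psi\rangle-\frac12\sum_{j,k}F(j,k)\psi(j)\psi(k)
\sum_i(\chi_i(j)-\chi_i(k))^2\\
&\le\langle\psi,F\psi\rangle+C\ell^{-2}\|\psi\|^2 .
\end{align*}
After a translation, we obtain a phase $x$ and a unit vector $\varphi$ supported in $W$
with $\|(H(x)-d)\varphi\|^2\le d^2+C\ell^{-2}$. On $\Sigma(v)$ the function $(t-d)^2-d^2$
is nonnegative, and it is at least $2d\eta$ outside $[-\eta,0]$. Since
$\eta\ell^2\ge C_1/4$, the spectral measure of $\varphi$ gives mass at least $9/10$ to
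$[-\eta,0]$ if $C_1$ is large. Thus $\mu(x)\ge\frac9{20}-\frac\eta{2d}\ge\frac25$, which
proves \eqref{mu}.

\textbf{Step 2. The perturbation.} Let $x_0$ be a maximum point of $\mu$, and put
$g(s)=\mu(x_0+\rho s)$. Lemma \ref{envelope} gives a function $\tilde g$ with
\[
g\le\tilde g\le g(0),\qquad|\tilde g''|\le1,
\]
which equals $g$ on a set $S_0\subset[-\frac14,\frac14]$ of measure at least $\frac18$. It
also gives $g(s)\ge g(0)-s^2/2\ge\frac14$ for $|s|\le\frac12$. On
$I=[x_0-\rho/2,x_0+\rho/2)$ define
\[
t(x_0+\rho s)=\eta\chi(s)/\tilde g(s).
\]
Let $\omega(x+j\alpha)=t(x)$ for $x\in I$ and $j\in W$, and let $\omega=0$ elsewhere. Since
$\tilde g'(0)=0$, we have $\omega\in C^{1,1}$ with
\[
0\le\omega\le4\eta,\qquad\|\omega'\|_\infty\le C\rho,\qquad\|\omega''\|_\infty\le C.
\]
So $\omega\to0$ in $C^r$ for every $r<2$. We set
\[
\theta=e^{-L\ell/3},\qquad v_n=v+(1-\theta)\omega-\eta .
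\]

\textbf{Step 3. The cocycle stays uniformly hyperbolic.} Fix a phase, and regard $\omega$
as a diagonal operator on $l^2(\Z)$. It is supported on translates of $W$ centered at the
visits of the orbit to $I$. These translates are at mutual distance at least $3\ell/4$.

Consider the corresponding block decomposition of $\mathcal K=\omega^{1/2}R\omega^{1/2}$.
The diagonal block of a visit $x\in I$ is at most $t(x)\mu(x)/\eta\le1$, because
$g\le\tilde g$. By Lemma \ref{decay} and Schur's test, the off-diagonal part has norm at
most $8\eta\sum_{k\ge3\ell/4}e^{-Lk/2}\le\theta$. Hence
$(1-\theta)\mathcal K\le1-\theta^2$, and $1-(1-\theta)\mathcal K$ is invertible. By the
Birman--Schwinger principle, so is $\eta-H-(1-\theta)\omega$. Thus $0\notin\Sigma(v_n)$.

\textbf{Step 4. The exponent drops.} Let $x\in X_n:=x_0+\rho S_0$, so that
$t(x)=\eta/\mu(x)$. Let $\varphi$ attain the maximum defining $\mu(x)$, and put
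$\psi=R(x)\varphi$. Then $\one_W\psi=\varphi/t(x)$, and therefore
\[
(H(x)+t(x)\one_W-\eta)\psi=0,\qquad\|\psi\|\le\frac1\eta,\qquad
\|\one_W\psi\|\ge\frac1{4\eta}.
\]
We have $\omega(x+j\alpha)=t(x)\one_W(j)$ for $j\in\Lambda$. So Lemma \ref{cancel}(a)
applies to the potential $v+\omega-\eta$, with $D_n=4\sqrt\ell$. Its transfer matrix across
$\Lambda$ has norm at most $e^{2L\ell/3}$.

Now replace $\omega$ by $(1-\theta)\omega$. By telescoping and Lemma \ref{upper}, the
matrix changes by at most $C\ell\theta e^{L'\ell}$, where $L'$ is as close to $L$ as we
wish. Hence $\|M_n(x)\|\le e^{3L\ell/4}$ on $X_n$, and Lemma \ref{cancel}(b) completes the
proof.
\end{proof}

\subsection{Liouville frequencies}
The key lemma produces an almost flat band. It is also proved in Section 4.

\begin{lemma}\label{flat}
Let $v\in C^\infty$, $0\in\Sigma(v)$ and $100L(v)<\beta(\alpha)$. Along a sequence of
indices $n$, there are potentials $v_n\to v$ in $C^\infty$ and intervals $I_n$ of length
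$\rho$ with the following property. For every $K$, all large $n$ and every $x\in I_n$,
there is a unit vector $\psi_x$ supported in $W$ such that
\[
\|H_{v_n}(x)\psi_x\|\le\ell^{-K}.
\]
\end{lemma}

\begin{theorem}\label{liouville}
Let $v\in C^\infty$, $0\in\Sigma(v)$ and $0<100L(v)<\beta(\alpha)$. Then there are
$w_n\to v$ in $C^\infty$ with $\limsup L(w_n)\le\frac{63}{64}L(v)$.
\end{theorem}

\begin{proof}
Fix a large $K$. Let $V_n$ be the Fourier partial sum of degree $\ell$ of the potential
$v_n$ from Lemma \ref{flat}. The $v_n$ are bounded in $C^\infty$, so $V_n-v_n$ decays
faster than any power of $\ell$ in every $C^k$. Write $H=H_{V_n}$ and $I=I_n$. Using
Lemma \ref{flat} with $K+1$, we get $\|H_\Lambda(x)\psi_x\|\le\ell^{-K}$ for $x\in I$. Put
\[
\eta=\ell^{1-K},\qquad G_j(x,E)=(H_\Lambda(x)-E)^{-1}(j,j).
\]

\textbf{Step 1. Choice of the energy.} Given $x\in I$, choose $j\in W$ with
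$|\psi_x(j)|\ge\ell^{-1/2}$. Let $\Pi$ be the spectral projection of $H_\Lambda(x)$ on
$[-\eta,\eta]$, and let $e_j$ be the $j$th basis vector. Since $\|(1-\Pi)\psi_x\|\le1/\ell$,
we have $\|\Pi e_j\|\ge\frac12\ell^{-1/2}$. Therefore
\[
\operatorname{Im}G_j(x,i\eta)\ge\frac1{8\ell\eta}.
\]
Choose $E\in\R$ at random according to harmonic measure at $i\eta$, whose density is
$\eta/\pi(E^2+\eta^2)$. The rational function $G_j(x,\cdot)$ preserves the upper half-plane
and the real line. So it carries this measure to harmonic measure at $G_j(x,i\eta)$, whose
density is at most $8\ell\eta/\pi$. It follows that each of the events
\[
|G_j(x,E)|<\ell^{K-3},\qquad\dist(E,\sigma(H_\Lambda(x)))<\eta\ell^{-2},\qquad|E|>\ell\eta
\]
has probability $O(1/\ell)$. By Fubini's theorem, there are $|E|\le\ell\eta$ and
$X\subset I$ with $|X|=(1-o(1))\rho$ such that
\begin{equation}\label{good}
\max_{j\in W}|G_j(x,E)|\ge\ell^{K-3},\qquad\|(H_\Lambda(x)-E)^{-1}\|\le\ell^{K+1}
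\qquad(x\in X).
\end{equation}
We fix this $E$ and write $G_j(x)=G_j(x,E)$.

\textbf{Step 2. The perturbation.} By Cramer's rule, $G_j$ is a quotient of trigonometric
polynomials of degree at most $\ell^2$. Unless it vanishes identically, it has the form
\[
G_j(z)=c\,e^{2\pi ikz}\prod_a(e^{2\pi iz}-\zeta_a)^{\pm1},
\]
where $|k|$ and the number of factors are at most $4\ell^2$. Remove from $X$ every $x$ with
$|e^{2\pi ix}-\zeta_a|\le\ell^{-5}$ for some $j\in W$ and some $a$. The measure removed is
$O(\ell^{-2})=o(\rho)$. For the remaining $x$, we have $|G_j'/G_j|\le C\ell^7$ on the
complex disc $|z-x|\le\ell^{-8}$. So on this disc
\begin{equation}\label{disc}
|G_j(z)|\ge\tfrac12|G_j(x)| .
\end{equation}

Divide $I$ into equal intervals $J$ of length between $\ell^{-10}$ and $\ell^{-9}$. Let
$\chi_J$ be the function $\chi$ rescaled to $J$. If $J$ meets $X$, choose
$x_J\in J\cap X$ and $j=j_J\in W$ with $|G_j(x_J)|\ge\ell^{K-3}$, and define
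\[
\omega(x+j_J\alpha)=-\chi_J(x)/G_{j_J}(x),\qquad x\in J.
\]
Let $\omega=0$ elsewhere. The sets $J+j_J\alpha$ are disjoint. By \eqref{disc} and Cauchy's
estimates,
\[
\|\omega\|_{C^k}\le C_k\ell^{10k+3-K}.
\]
Hence $w_n:=V_n+\omega-E$ converges to $v$ in $C^k$ whenever $10k+3<K$.

\textbf{Step 3. The exponent drops.} Let $X_n$ consist of the points of $X$ in the middle
halves of the intervals $J$. Then $|X_n|\ge(\frac12-o(1))\rho$. Let $x\in X_n\cap J$ and
$j=j_J$. Among the sites of $\Lambda$, the perturbation acts only at $j$, where it equals
$-1/G_j(x)$. So $\psi=(H_\Lambda(x)-E)^{-1}e_j$, extended by zero, satisfies
$H_{w_n}(x)\psi=0$ on $\Lambda$. By \eqref{good} and \eqref{disc}, $|\psi(j)|\ge1$ and
$\|\psi\|\le\ell^{K+1}$. Both parts of Lemma \ref{cancel} now apply and give
$\limsup L(w_n)\le\frac{63}{64}L(v)$. A diagonal argument in $K$ gives convergence in
$C^\infty$.
\end{proof}

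\section{Proof of Lemmas \ref{decay} and \ref{flat}}

\subsection{Proof of Lemma \ref{decay}}
Let $j<k$ and $\Delta=\Z\cap(j,k)$. Let $\lambda_i$ be the eigenvalues of $H_\Delta(x)$.
Let $G$, $G_+$ and $G_\Delta$ be the resolvents at a non-real $z$ of $H(x)$ and of its
restrictions to $[j+1,\infty)$ and $\Delta$. Two applications of the resolvent identity give
\[
|G(j,k)|=|G(j,j)|\,|G_\Delta(j+1,k-1)|\,|G_+(k,k)|
\le|\operatorname{Im}z|^{-2}\prod_i|z-\lambda_i|^{-1}.
\]
The function $\log|G(j,k)|$ is subharmonic for $|z-\eta|<\eta$. Average it over the circle
$|z-\eta|=\eta/2$. For any fixed small $\delta>0$ we obtain
\begin{align}
\log|R(j,k)|&\le-\sum_i\log\max(|\lambda_i-\eta|,\eta/2)+C\log\ell\notag\\
&=-\sum_i\log\max(|\lambda_i-\eta|,\delta)+\int_{\eta/2}^\delta\nu(s)\frac{ds}s+C\log\ell,
\label{split}
\end{align}
where $\nu(s)=\#\{i:|\lambda_i-\eta|<s\}$. By unique ergodicity, the normalized counting
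measures of the $\lambda_i$ converge weakly to $dN$, uniformly in $x$. So by
\eqref{thouless} the first term in \eqref{split} is at most $-(L-o(1))|\Delta|$.

It remains to bound $\nu$ at every phase. Put $N^*(s)=N(s)-N(-s)$ and
$\Delta'=\Delta+\{0,\dots,\ell-1\}$, so that $|\Delta'|\le4|\Delta|$. For every $x'$, some
$x'+m\alpha$ with $0\le m<\ell$ is within $2/\ell$ of $x$. Thus $H_\Delta(x)$ is within
$C/\ell$ in norm of a diagonal block of $H_{\Delta'}(x')$. Cutting one bond has rank two.
Hence $\nu(s)$ exceeds by at most a constant the number of eigenvalues of $H_{\Delta'}(x')$
in $[-s-C/\ell,s+C/\ell]$.

The mean of the latter number over $x'$ is at most $|\Delta'|N^*(s+C/\ell)+C$, as one sees
by cutting a long interval into translates of $\Delta'$. Therefore
$\nu(s)\le4|\Delta|N^*(s+C/\ell)+C$. Splitting the integral at $s=C/\ell$, we get
\[
\int_{\eta/2}^\delta\nu(s)\frac{ds}s\le
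4|\Delta|\Big(CN^*(2C/\ell)\log\ell+\int_0^{2\delta}N^*(s)\frac{ds}s\Big)+C\log\ell .
\]
Since $L(v)$ is finite, \eqref{thouless} gives $\int_0^1N^*(s)\,ds/s<\infty$. As $N^*$ is
monotone, this also implies $N^*(s)\log(1/s)\to0$ as $s\to0$. Choose $\delta$ so that
$4\int_0^{2\delta}N^*(s)\,ds/s<L/4$. Then $\log|R(j,k)|\le-(\frac34L-o(1))|\Delta|$, and
the lemma follows.\qed

\subsection{Proof of Lemma \ref{flat}}
Choose $L(v)<L'<L''<\beta(\alpha)/100$, and restrict to the infinitely many $n$ for which
\[
\Gamma:=\ell^{1/100}\ge e^{L''q}.
\]
All potentials below converge to $v$ in $C^\infty$, all energies tend to $0$, and all
frequencies lie between $p/q$ and $\alpha$. By Lemma \ref{upper} and the product rule, a
derivative of order $k$ of a transfer matrix of length at most $q$ is bounded by
$C_kq^{2k}e^{L'q}$. This holds for derivatives in the phase, the energy and the frequency.
So for large $n$:
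\begin{equation}\label{Gamma}
\text{these matrices and their derivatives of any fixed order are bounded by }\Gamma.
\end{equation}

\textbf{Step 1. An extremum of a band.} Let $\lambda_1(x)\le\dots\le\lambda_q(x)$ be the
eigenvalues of the operator on $l^2(\Z/q\Z)$ with potential $v(x+jp/q)$. They are
$1/q$-periodic and uniformly Lipschitz in $x$. Since $0\in\Sigma(v)$, the operator $H_v(0)$
has finitely supported approximate null vectors. So for some $j=j(n)$ we have
$\lambda_j(0)=o(1)$, and hence $\sup_x|\lambda_j(x)|=o(1)$. By Floquet theory, the transfer
matrix over one period has trace $2+\prod_i(E-\lambda_i(x))$, and $\lambda_i<\lambda_{i+1}$
whenever $q-i$ is odd.

Let $x_0$ be a maximum point of $\lambda_j$ if $q-j$ is even, and a minimum point if $q-j$
is odd. Put $E_*=\lambda_j(x_0)$. Let $B^0(s)=(b_{ik}(s))$ be the transfer matrix over one
period with frequency $p/q$, phase $x_0+s$ and energy $E_*$. Let $T(s)=\tr B^0(s)$. We
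claim that
\begin{equation}\label{jet}
T(0)=2,\qquad T'(0)=0,\qquad T''(0)\ge0 .
\end{equation}
Suppose that $q-j$ is even. For small $s$,
\[
T(s)-2=P(s)\,\big(E_*-\lambda_j(x_0+s)\big)\big(\lambda_{j+1}(x_0+s)-E_*\big),
\]
where $P$ is continuous and positive. The last factor is omitted if $j=q$. If $j=q$ or
$\lambda_{j+1}(x_0)>E_*$, then $T\ge2$ near $0$.

Otherwise $E_*$ is a double eigenvalue. By first-order perturbation theory, the two
eigenvalues are $E_*+a_1s+o(s)$ and $E_*+a_2s+o(s)$. The smaller one has a maximum at
$s=0$, so $a_1a_2\le0$. Then $T(s)-2=-P(0)a_1a_2s^2+o(s^2)$. In both cases \eqref{jet}
holds. If $q-j$ is odd, argue in the same way with
$(\lambda_j-E_*)(E_*-\lambda_{j-1})$.

By \eqref{jet} and \eqref{Gamma}, $T(s)\ge2-\Gamma|s|^3$.

\textbf{Step 2. Two barriers.} Let $\xi(s)$ and $\zeta(s)$ be polynomials vanishing at $0$,
to be chosen. Define $u$ by adding to $v$ the bump $\zeta(s)\chi(qs)$ at the points
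$x_0+s$, and the bump $-\xi(s)\chi(qs)$ at the points $x_0+(q-1)p/q+s$. For $|s|\le1/(4q)$,
the transfer matrix of $u$ over one period is
\[
B^1(s)=\begin{pmatrix}1&\xi\\0&1\end{pmatrix}B^0(s)\begin{pmatrix}1&0\\\zeta&1\end{pmatrix},
\qquad\tr B^1=T+\xi b_{21}+\zeta b_{12}+\xi\zeta b_{22}.
\]
We also choose a length $y$. There are two cases.

\emph{Case 1: $|b_{21}(0)|\ge\Gamma^{-6}$ or $|b_{12}(0)|\ge\Gamma^{-6}$.} Suppose the
former; in the other situation exchange the roles of $\xi$ and $\zeta$. Take $\zeta=0$,
$\xi=\pm\Gamma^{-1}s^2$ with the sign of $b_{21}(0)$, and $y=\Gamma^{-9}$. For $|s|\le y$,
\[
\tr B^1(s)-2\ge\Gamma^{-1}s^2(\Gamma^{-6}-\Gamma|s|)-\Gamma|s|^3\ge\tfrac12\Gamma^{-7}s^2 .
\]

\emph{Case 2: both entries are smaller than $\Gamma^{-6}$.} Since $B^0(0)$ has trace $2$
and determinant $1$, we have $(b_{22}(0)-1)^2=-b_{12}(0)b_{21}(0)$. Take $y=\Gamma^{-4}$.
Then $b_{22}(s)\ge\frac34$ for $|s|\le y$. Take $\xi=\zeta=\pm\Gamma^{-1}s$, with the sign
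for which $\pm(b_{12}+b_{21})'(0)\ge0$. For $y/3\le|s|\le y$,
\[
\tr B^1(s)-2\ge\tfrac34\Gamma^{-2}s^2-2\Gamma^{-7}|s|-2\Gamma|s|^3
\ge\tfrac12\Gamma^{-2}s^2 .
\]

In both cases $\|u-v\|_{C^k}\le C_kq^k/\Gamma\to0$. Moreover
$\Gamma^{-9}\le y\le\Gamma^{-4}$, and
\begin{equation}\label{barrier}
\tr B^1(s)\ge2+2\Gamma^{-26}\qquad(y/3\le|s|\le y).
\end{equation}
The potentials $u$ and $v$ agree at all the points $x_0+jp/q$.

\textbf{Step 3. A solution between the barriers.} We return to the frequency $\alpha$. Let
$m_*=\lfloor y/\rho\rfloor$, so that $\frac12\Gamma^{91}\le m_*\le2\ell\Gamma^{-4}$. The
interval $\Delta=\Z\cap[-qm_*-1,qm_*]$ is contained in $W$.

Let $\varphi$ be a nonzero $q$-periodic solution for the frequency $p/q$, the phase $x_0$
and the energy $E_*$. Put
\[
f(j)=\max\Big(0,1-\frac{|j|}{q\sqrt\ell}\Big)\varphi(j).
\]
On the support of $f$ we have $|j\alpha-jp/q|\le\ell^{-1/2}$, and the cutoff has slope at
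most $\ell^{-1/2}$. Hence $\|(H_u(x_0)-E_*)f\|\le C\ell^{-1/2}\|f\|$.

Expand $f$ in eigenvectors of the restriction of $H_u(x_0)$ to $\Delta$. There are at most
$\ell$ of them. So there is a unit eigenvector $\psi$, with eigenvalue
$E_1=E_*+O(\ell^{-1/2})$, such that $|\langle\psi,f\rangle|\ge\|f\|/(2\sqrt\ell)$. In
particular, $|\psi(j)|\ge1/(2\ell)$ for some $|j|\le q\sqrt\ell$.

We define $v_n=u-E_1$, and we let $I_n$ be the interval between $x_0$ and $x_0+h$. Let
$B(\tau)$ be the $q$-step transfer matrix of $v_n$ with frequency $\alpha$, phase
$x_0+\tau h$ and energy $0$. By \eqref{Gamma}, for $|\tau|\le m_*$ and each fixed $k\ge1$,
\begin{equation}\label{slow}
\|B(\tau)-B^1(\tau h)\|\le C\Gamma^{-49},\qquad\|B^{(k)}(\tau)\|\le\Gamma\ell^{-k}.
\end{equation}
The vectors $Y_m=(\psi(qm),\psi(qm-1))$, $|m|\le m_*$, satisfy
\[
Y_{m+1}=B(m)Y_m,\qquad|Y_m|\le1 .
\]
By \eqref{Gamma}, $|Y_{m_0}|\ge\ell^{-2}$ for some $|m_0|\le\sqrt\ell+1$.

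Recall that $B+B^{-1}=(\tr B)\,\mathrm{Id}$. For $m_*/2\le|m|<m_*$, it follows from
\eqref{barrier} and \eqref{slow} that
\[
|Y_{m+1}|+|Y_{m-1}|\ge\big|(B(m)+B(m-1)^{-1})Y_m\big|\ge(2+\Gamma^{-26})|Y_m| .
\]
Let $m_1=\lfloor3m_*/4\rfloor$. The discrete maximum principle on each of the two barriers
gives
\begin{equation}\label{tiny}
|Y_{\pm m_1}|\le2\exp(-\Gamma^{-13}m_*/10)\le e^{-\Gamma}.
\end{equation}

\textbf{Step 4. Interpolation to the other phases.} The matrix $Z=B^1(0)-\mathrm{Id}$
satisfies $Z^2=0$ and $\|Z\|\le2\Gamma$. We use the norm
\[
|Y|_*=|Y|+\Gamma|ZY|,\qquad|Y|\le|Y|_*\le3\Gamma^2|Y| .
\]
In the associated operator norm, $\|Z\|_*\le\Gamma^{-1}$, and
$\|M\|_*\le3\Gamma^2\|M\|$ for every matrix $M$. By \eqref{Gamma} and \eqref{slow}, we have
$\|B(\tau)-B^1(0)\|\le2\Gamma^{-3}$ for $|\tau|\le m_*$. So for each fixed $k\ge0$,
\begin{equation}\label{nearid}
\|(B-\mathrm{Id})^{(k)}(\tau)\|_*\le C\Gamma^{-k-1}\qquad(|\tau|\le m_*).
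\end{equation}
Write $\nabla Y_m=Y_{m+1}-Y_m=(B(m)-\mathrm{Id})Y_m$. Induction on $k$, using the discrete
Leibniz rule and \eqref{nearid}, gives
\[
|\nabla^kY_m|_*\le C_k\Gamma^{-k}|Y_m|_*\qquad(|m|\le m_1).
\]

Fix a large integer $K'$, and consider Newton's polynomials
\[
P_m(\tau)=\sum_{k=0}^{K'}\binom\tau k\nabla^kY_m .
\]
They satisfy $P_m(i)=Y_{m+i}$ for $i=0,\dots,K'$. On $[0,K']$, with constants depending
on $K'$,
\begin{equation}\label{newton}
|P_m-Y_m|_*\le C\Gamma^{-1}|Y_m|_*,\qquad|P_m^{(k)}|_*\le C\Gamma^{-k}|Y_m|_* .
\end{equation}
For $-m_1\le m<m_1$, the function $F_m(\tau)=P_{m+1}(\tau)-B(m+\tau)P_m(\tau)$ vanishes at
$\tau=0,\dots,K'$. The polynomials have degree at most $K'$. So each nonzero term of
$F_m^{(K'+1)}$ contains a derivative of $B$, and \eqref{nearid} and \eqref{newton} give
$|F_m^{(K'+1)}|\le C\Gamma^{-K'-2}|Y_m|_*\le C\Gamma^{-K'}$. The interpolation error
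formula yields
\begin{equation}\label{defect}
|F_m(\tau)|\le C\Gamma^{-K'}\qquad(0\le\tau\le1).
\end{equation}

Let $x=x_0+\tau h\in I_n$. On each block $qm\le j<q(m+1)$ with $-m_1\le m<m_1$, let
$\psi^\tau$ be the solution of $H_{v_n}(x)\phi=0$ with initial data
$(\phi(qm),\phi(qm-1))=P_m(\tau)$. Let $\psi^\tau=0$ outside these blocks.

The transfer matrix across the $m$th block is $B(m+\tau)$. So $H_{v_n}(x)\psi^\tau$ is
supported at the junctions of the blocks. At an inner junction its values are, up to sign,
the components of some $F_m(\tau)$. At the two ends they are bounded by \eqref{tiny},
\eqref{newton} and \eqref{defect}. Hence
\[
\|H_{v_n}(x)\psi^\tau\|\le C\ell\,\Gamma^{-K'}.
\]
On the other hand, \eqref{newton} gives $|P_{m_0}(\tau)|\ge|Y_{m_0}|/(6\Gamma^2)$. Together
with \eqref{defect}, this shows that $\|\psi^\tau\|\ge\ell^{-3}$ if $K'\ge400$. Taking
$K'=100(K+5)$ and $\psi_x=\psi^\tau/\|\psi^\tau\|$ proves the lemma.\qed

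\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{full}(i)]
Take $E=0$ and
\[
\mathcal Y=\{v\in C^\infty:\ 0\in\Sigma(v),\ 100L(v)<\beta(\alpha)\}.
\]
This is a relatively open subset of a closed set. Let $v\in\mathcal Y$ with $L(v)>0$, and
let $w_n$ be given by Theorem \ref{liouville}. Then $\dist(0,\Sigma(w_n))\to0$. By
Lemma \ref{return}, after subtracting small constants we may assume that
$0\in\Sigma(w_n)$, without losing the bound on $\limsup L(w_n)$. Then $w_n\in\mathcal Y$
for large $n$, and Lemma \ref{baire} applies.
\end{proof}

Every $v\in C^r$ with $0\in\Sigma(v)$ is a limit of smooth potentials with the same
property: approximate $v$ and subtract a small constant. So we have also proved the
approximation statement of Theorem \ref{full}(ii) for $\beta(\alpha)=\infty$.

\begin{proof}[Proof of Theorem \ref{main}]
Take $E=0$. If $\beta(\alpha)=\infty$, then (b) has just been proved.

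Let $r<2$ and $\mathcal Y=\partial\UH^r(0)$. Let $v\in\mathcal Y$ with $L(v)>0$. Since
$\UH^r(0)$ is open, $v$ is a limit of smooth elements of it. Subtracting small constants,
we get smooth $u_k\to v$ for which $0$ is an endpoint of a gap. These belong to
$\mathcal Y$, and $\limsup L(u_k)\le L(v)$.

If $L(u_k)=0$, put $w_k=u_k$. Otherwise, Theorem \ref{edge} and Lemma \ref{return} give a
potential $w_k$, within $1/k$ of $u_k$ in $C^r$, for which $0$ is an endpoint of a gap and
$L(w_k)\le\frac{63}{64}L(u_k)+1/k$. Thus $w_k\in\mathcal Y$, $w_k\to v$ and
$\limsup L(w_k)<L(v)$. Lemma \ref{baire} gives (b).

Conversely, let $r\ge2$ and $\beta(\alpha)<\infty$. The $\cos$-type functions form a
nonempty open subset of $C^r$. By Theorem \ref{LKthm}, it is covered by the sets
\[
\mathcal F_k=\{u\in C^r:\ L(E,\lambda u)\ge\tfrac12\log\lambda
\text{ for all }E\in\R,\ \lambda\ge k\},\qquad k\ge2 .
\]
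These are closed by upper semicontinuity. By Baire's theorem, some $\mathcal F_k$ has an
interior point $u$. The potential $v=ku-\max\Sigma(ku)$ belongs to $\partial\UH^r(0)$, and
$L\ge\frac12\log k$ in a neighborhood of $v$. So (b) fails.
\end{proof}

\begin{proof}[Proof of Theorem \ref{full}(ii)]
Apply Theorem \ref{GSthm} to all trigonometric polynomials $u$ with rational coefficients,
and to all rectangles $\Omega\times J$ with rational vertices on which the LE of $u$ is
positive. Let $\mathcal A$ consist of the irrationals outside the resulting countably many
null sets. The LE of $u$ is jointly continuous in the frequency and the energy at
irrational frequencies \cite{BJ}. So if $\alpha\in\mathcal A$, $E\in\Sigma(u)$ and
$L(E,u)>0$, then $E$ is a limit of points outside $\Sigma(u)$.

Let $\alpha\in\mathcal A$, $r<2$, $v\in C^r$ and $0\in\Sigma(v)$. Then $v$ is a limit of
potentials $u-E$ with $u$ as above and $E\in\Sigma(u)$. Each of them either has zero LE or
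belongs to $\partial\UH^r(0)$. Theorem \ref{main} now gives the approximation. The
description of the continuity points follows, because $L$ is continuous at uniformly
hyperbolic cocycles and, by upper semicontinuity, at its zeros.
\end{proof}

\begin{proof}[Proof of Corollary \ref{generic}]
Let $J$ be a closed interval with rational endpoints, and let $k\ge1$. Let
$\mathcal O_{J,k}$ be the set of $v$ such that either $\Sigma(v)\cap J=\varnothing$, or
$L(E,v)<1/k$ for some $E$ with $\dist(E,J)<1/k$. This set is open, and it is dense by
Theorem \ref{full}(ii).

Let $v$ belong to all the sets $\mathcal O_{J,k}$. Every point of $\Sigma(v)$ is a limit of
energies along which the LE tends to $0$. By Lemma \ref{return}, these energies can be
taken in $\Sigma(v)$. So each set $\{E\in\Sigma(v):L(E,v)<1/k\}$ is open and dense in
$\Sigma(v)$. The first assertion follows from Baire's theorem.

Now let $\beta(\alpha)=\infty$, and take $v_n$ from Lemma \ref{flat}. Along an orbit, place
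the appropriate translate of $\psi_x$ at each visit $x$ to $I_n$. These vectors have
disjoint supports, and so do their images under $H_{v_n}$. Hence
$\|H_{v_n}\psi\|\le\ell^{-K}\|\psi\|$ on their span. The visits have density $\rho$, so
\[
N(\ell^{-K},v_n)-N(-\ell^{-K},v_n)\ge\rho\ge\frac1{2\ell}.
\]
Let $\mathcal O'_{J,k}$ be the set of $v$ such that either $\Sigma(v)\cap J=\varnothing$, or
\[
N(E+\delta,v)-N(E-\delta,v)>\delta^{1/k}
\]
for some $0<\delta<1/k$ and some $E$ with $\dist(E,J)<1/k$. This set is open. Taking $K=2k$
above shows that it is dense. If $v$ belongs to all the sets $\mathcal O'_{J,k}$, its IDS
is not H\"older continuous near any point of $\Sigma(v)$. Local H\"older continuity passes
from the LE to the IDS through \eqref{thouless} and the Hilbert transform \cite{GS1}. So
the same is true of the LE.
\end{proof}

\section{Appendix}

\subsection{Continued fractions}\label{arith}
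With $\ell=q_{n+1}$ and $\rho=|q_n\alpha-p_n|$, the classical estimates are
\[
\frac1{\ell+q_n}\le\rho\le\frac1\ell,\qquad\dist(j\alpha,\Z)\ge\rho\quad(0<j<\ell).
\]
So successive visits of an orbit to a half-open interval of length $\rho$ are at least
$\ell$ steps apart. Also $|j\alpha-jp_{n+1}/\ell|\le1/\ell$ for $0\le j<\ell$. Hence any
$\ell$ consecutive points of an orbit are $2/\ell$-dense in $\T$.

\subsection{Envelopes of semiconvex functions}
The following is a one-dimensional form of the regularization of Lasry and Lions \cite{LL},
with an estimate of the contact set.

\begin{lemma}\label{envelope}
Let $g:\R\to\R$ attain its maximum at $0$, and let $g(s)+s^2/2$ be convex. Then
$g(s)\ge g(0)-s^2/2$. Moreover, there is $\tilde g\in C^{1,1}$ with
\[
g\le\tilde g\le g(0),\qquad|\tilde g''|\le1,\qquad
\big|\{\tilde g=g\}\cap[-\tfrac14,\tfrac14]\big|\ge\tfrac18 .
\]
\end{lemma}
\begin{proof}
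Since $g\le g(0)$, a supporting line of $g+s^2/2$ at $0$ is horizontal. This proves the
first claim.

Let $\Phi$ be the least concave majorant of $g-s^2/2$, and put $\tilde g=\Phi+s^2/2$. Then
$\Phi\le g(0)-s^2/2$, so $g\le\tilde g\le g(0)$. On the open set $\{\tilde g>g\}$, the
function $\Phi$ is locally affine, and so $\tilde g+s^2/2$ is locally convex. At every
other point, a supporting line of $g+s^2/2$ also supports $\tilde g+s^2/2$. Thus
$\tilde g+s^2/2$ has a local supporting line at every point, and it is convex. It follows
that $-2\le\Phi''\le0$, that is, $|\tilde g''|\le1$.

Finally, $\Phi(0)=g(0)$ and $\Phi(\pm\frac14)\le g(0)-\frac1{32}$. By concavity,
$\Phi'(-\frac14)-\Phi'(\frac14)\ge\frac14$. Since $\Phi''=0$ on $\{\tilde g>g\}$ and
$|\Phi''|\le2$, the contact set in $[-\frac14,\frac14]$ has measure at least $\frac18$.
\end{proof}

\end{document}
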